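\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\rr}{\mathsf r}
\newcommand{\D}{\mathrm D}
\newcommand{\X}{\mathcal X}
\newcommand{\Lin}{\mathcal L}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Interior vacuum and vortex sheet formation from smooth data in the 2D compressible Navier--Stokes equations with superlinear BD viscosity}
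\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth solutions of the two-dimensional compressible Navier--Stokes equations with the Bresch--Desjardins viscosities $\mu=\rho^\alpha$, $\lambda=(\alpha-1)\rho^\alpha$ and pressure $\rho^\gamma$ can reach vacuum in finite time in the interior of the fluid. For all $1<\alpha\le5/2$ and $\gamma\ge\alpha$, in the plane and in a disk, we construct $C^\infty$ axisymmetric data with density bounded away from zero whose solution breaks down on a circle. No force is applied and the boundary plays no role. The density and velocity stay bounded, the minimum of the density vanishes like a power of the remaining time, and the tangential velocity develops a jump. Smooth axisymmetric flows in a disk are known to be global for $1/2<\alpha\le1$, so the shallow water exponent $\alpha=1$ is the threshold for large-data regularity in this class. For $\alpha>1$, earlier work produced vacuum only at a no-slip wall and excluded it in the interior of spherically symmetric flows. The new mechanism is a feedback: shear concentrates where the viscosity is small, and the resulting variation of the centrifugal force removes more mass from that place. The proof combines a self-similar layer with an anomalous exponent, a maximum principle for third-order material derivatives, and a finite-dimensional topological selection of the data.
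\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\mathcal D$ be a disk $B_R\subset\R^2$, or the whole plane, in which case we put $R=\infty$. We study in $\mathcal D$ the isentropic system
\begin{equation}\label{eq:ns}
\left\{
\begin{aligned}
&\partial_t\rho+\divg(\rho\bu)=0,\\
&\partial_t(\rho\bu)+\divg(\rho\bu\otimes\bu)+\nabla\rho^\gamma
=\divg\bigl(\mu(\rho)(\mathbb D\bu+\sigma\mathbb A\bu)\bigr)
+\nabla\bigl(\lambda(\rho)\divg\bu\bigr),
\end{aligned}
\right.
\end{equation}
where $\mathbb D\bu$ and $\mathbb A\bu$ are the symmetric and antisymmetric parts of $\nabla\bu$, and
\[
\mu(\rho)=\rho^\alpha,\qquad \lambda(\rho)=(\alpha-1)\rho^\alpha,\qquad \sigma\in\{0,1\}.
\]
These coefficients obey the Bresch--Desjardins (BD) relation. The value $\sigma=0$ gives the physical stress, and $\sigma=1$ gives the frequently used operator $\divg(\mu\nabla\bu)$. In the disk we impose $\bu=0$ on $\partial B_R$.

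An axisymmetric solution has the form
\[
\rho=\rho(t,r),\qquad \bu=u(t,r)\,e_r+r\,\Omega(t,r)\,e_\theta,\qquad r=|x|,
\]
where $\Omega$ is the angular velocity. With $D_t=\partial_t+u\partial_r$, system \eqref{eq:ns} becomes
\begin{equation}\label{eq:polar}
\left\{
\begin{aligned}
&D_t\rho+\frac{\rho}{r}(ru)_r=0,\\
&\rho\,(D_tu-r\Omega^2)+(\rho^\gamma)_r
=\Bigl[\frac{\alpha}{r}\rho^\alpha(ru)_r\Bigr]_r-\frac ur(\rho^\alpha)_r,\\
&\rho\,D_t(r^2\Omega)=\frac{1+\sigma}{2r}\bigl(\rho^\alpha r^3\Omega_r\bigr)_r+\sigma r(\rho^\alpha)_r\Omega .
\end{aligned}
\right.
\end{equation}

For $\alpha>1$ the kinematic viscosity $\rho^{\alpha-1}$ vanishes with the density. A basic question is whether such a fluid can tear by itself, that is, whether a smooth flow with positive density can develop vacuum away from all boundaries.

With constant viscosities, small smooth perturbations of a positive equilibrium are global \cite{MN}, and large data have global weak solutions \cite{Lions,FNP}. For density-dependent viscosities, the entropy of Bresch, Desjardins and Lin \cite{BD,BDL} led to global weak solutions \cite{GJX,LX,VY,BVY}. These are allowed to contain vacuum and so leave the question open.

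In one dimension the known results exclude vacuum. Mellet--Vasseur \cite{MV} and Haspot \cite{Haspot} proved global regularity for $\alpha<1/2$ and $1/2<\alpha\le1$, respectively. Constantin--Drivas--Nguyen--Pasqualotto \cite{CDNP} and Burtea--Haspot \cite{BH} reached $\alpha>1$ by one-sided bounds on an effective quantity. For radial flows without swirl and $\alpha\le1$, global solutions with large data were obtained by Huang--Meng--Zhang \cite{HMZ}, Chen--Zhang--Zhu \cite{CZZ1,CZZ2} and Lei \cite{Lei}, and by K.~Li \cite{KLi} without the BD relation.

Two recent papers are closest to ours. Huang and Li \cite{HL} considered spherically symmetric flows in a three-dimensional ball with $1<\alpha<\gamma$. They showed that, while the density is bounded above, it stays bounded below on every smaller ball. For $\alpha<11.7$ and $2\alpha-1\le\gamma<3\alpha-1$, they proved global existence when the effective velocity is nonnegative at the wall, and they constructed data of the opposite sign that cavitate at the wall. Their sequel \cite{HL2} proves global regularity in $\R^3$ with vacuum at infinity. Huang, Lei and Meng \cite{HLM} allowed swirl. They proved that in a disk, for both values of $\sigma$, every compatible axisymmetric $H^3$ datum with positive density has a global classical solution with density bounded above and below, provided that $1/2<\alpha\le1$ and $\gamma>1$.

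Other known singularities are of a different nature. The blow-up results of Xin \cite{Xin} and Li--Pan--Zhu \cite{LPZ} require vacuum in the data. In the three-dimensional implosions of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}, Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} and Chen--Liu--Zhu \cite{CLZ}, the density becomes infinite and viscosity is a perturbation of an Euler flow.

Here we show that interior vacuum does form in \eqref{eq:polar} as soon as $\alpha$ exceeds $1$. The following formal argument explains why. The effective velocity $v=u+\alpha\rho^{\alpha-2}\rho_r$ satisfies
\begin{equation}\label{eq:effective}
D_tv+\frac\gamma\alpha\rho^{\gamma-\alpha}(v-u)=r\Omega^2 .
\end{equation}
The proofs in \cite{BH,HL} rest on an upper bound for $v_r/\rho$, which is available when the right side is absent. Now suppose that a thin layer of low density separates a slowly rotating core from a faster exterior. The viscous torque is almost constant across the layer. In the mass coordinate $m$ this says that $\Omega_m\approx F(t)\rho^{-\alpha-1}$, so the shear is largest where the density is smallest. If radial inertia and pressure are neglected, \eqref{eq:effective} gives
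\begin{equation}\label{eq:feedback}
\partial_t(\rho^\alpha)_{mm}\approx 2\,\Omega\,F(t)\,\rho^{-\alpha-1}.
\end{equation}
Thus the minimum of the density sharpens fastest where it is deepest.

Let $\tau$ be the remaining time, and suppose that $\rho\sim\tau^k$ in a layer of mass $\tau^b$ across which $\Omega$ changes by order one. Then \eqref{eq:feedback} forces $b+1=\alpha k$, and the layer has width $\tau^\beta$ with
\[
\beta=b-k=(\alpha-1)k-1 .
\]
The relative radial acceleration $\tau^{\beta-2}$ is negligible when $\beta>2$. This is possible only if $\alpha>1$. It is the same threshold as in the finite-capacity argument of \cite{HL}. There the wall supplies a corner in the profile of $\rho^\alpha$, whereas here the flow has to create a cusp from smooth data.

Scaling does not determine $\beta$. We select it by requiring that the total width of the layer carry no singular term, so that the surrounding fluid does not feel the singularity at leading order. A similar selection of an anomalous exponent by an integral condition occurs in Papageorgiou's analysis of viscous threads \cite{Pap}. The topological choice of the data follows the tradition of \cite{BK,MZ}, and the splitting of the linearized operator into a decaying and a compact part is also used in \cite{MRRS,BCG}.

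Section~2 contains the statements. Section~3 introduces mass coordinates and the local theory, and Section~4 constructs the self-similar layer. Section~5 proves the a priori estimates. Section~6 constructs the data and identifies the terminal state.

\section{Main results}

We call $(\rho_0,\bu_0)$ \emph{admissible} if it is axisymmetric, belongs to $C^\infty(\overline{\mathcal D})$, and has $\inf\rho_0>0$. In the disk we also require the no-slip compatibility conditions of all orders. In the plane we require the datum to be a constant state at rest outside a compact set. A constant state at rest is admissible in both cases. The parameter range is
\begin{equation}\label{eq:range}
1<\alpha\le\tfrac52,\qquad \gamma\ge\alpha,\qquad \sigma\in\{0,1\}.
\end{equation}

\begin{theorem}[Interior vacuum in finite time]\label{thm:vacuum}
Assume \eqref{eq:range}. There is an exponent $\beta\in(2,3)$, depending only on $\alpha$, with the following property. Let $(\rho^\circ,\bu^\circ)$ be any admissible datum and let $0<\varepsilon<r_0<R-\varepsilon$. For every sufficiently small $T>0$ there is an admissible datum, equal to $(\rho^\circ,\bu^\circ)$ outside the annulus $\{|r-r_0|<\varepsilon\}$, whose smooth solution has lifespan exactly $T$.

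The material circle $r=\rr(t)$ with $\rr(0)=r_0$ stays in this annulus. With $k=(\beta+1)/(\alpha-1)$, one has on $[0,T)\times\mathcal D$
\begin{equation}\label{eq:density-law}
C^{-1}\le
\frac{\rho(t,r)}{\min\bigl\{1,\;T-t+|r-\rr(t)|^{1/\beta}\bigr\}^{k}}
\le C .
\end{equation}
\end{theorem}

\begin{theorem}[Formation of a vortex sheet]\label{thm:sheet}
The solutions of Theorem~\ref{thm:vacuum} satisfy
\[
\|\bu(t)\|_{L^\infty}\le C,\qquad
C^{-1}(T-t)^{-\beta}\le\|\nabla\bu(t)\|_{L^\infty}\le C(T-t)^{-\beta}.
\]
As $t\uparrow T$, the radius $\rr(t)$ tends to a limit $r_*$, the functions $\rho$ and $u$ converge uniformly, and $\Omega$ converges locally uniformly away from $r=r_*$. The terminal density vanishes exactly on the circle $r=r_*$. The terminal angular velocity has one-sided limits there, and
\[
\Omega(T,r_*+0)-\Omega(T,r_*-0)=\omega_+-\omega_->0,
\]
where $\omega_\pm$ are the constants of Lemma~\ref{lem:profile}.
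\end{theorem}

Combining Theorem~\ref{thm:vacuum} with \cite{HLM} gives a dichotomy.

\begin{corollary}[The threshold $\alpha=1$]\label{cor:threshold}
Let $\mathcal D$ be a disk, $1/2<\alpha\le5/2$, $\gamma>1$, $\gamma\ge\alpha$ and $\sigma\in\{0,1\}$. Every admissible datum has a global classical solution with positive density if and only if $\alpha\le1$.
\end{corollary}

\begin{remark}
The background $(\rho^\circ,\bu^\circ)$ is arbitrary. Hence, once swirl is allowed, no condition on the data near the wall can guarantee global existence, and an upper bound for the density does not prevent interior vacuum. So the sign criterion and the localization theorem of \cite{HL} have no analogue for axisymmetric flows. Adding a periodic third variable gives the same singularity for the three-dimensional equations in $\mathcal D\times\mathbb T$.
\end{remark}

\paragraph{Architecture of the proof.}
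\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item Lemmas~\ref{lem:profile} and \ref{lem:selection} construct an exact self-similar solution of a reduced system without radial inertia, and select $\beta$.
\item Lemma~\ref{lem:expansion} shows that a true solution follows the reduced system as long as two remainders are small. Proposition~\ref{prop:third} proves this smallness by a maximum principle.
\item The linearized reduced flow has only finitely many slow or growing modes (Lemma~\ref{lem:linear}). Proposition~\ref{prop:data} realizes them by smooth data, and Brouwer's theorem removes them in Proposition~\ref{prop:trapping}.
\end{enumerate}

\begin{remark}[Scope]
The data are selected from a finite-dimensional family, and we do not claim that the singularity is stable. The bound $\alpha\le5/2$ serves to ensure $k>2$, which the barrier in Proposition~\ref{prop:third} needs. We do not know what happens for larger $\alpha$, or for flows without spherical symmetry in a three-dimensional ball.
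\end{remark}

\section{Preliminaries}

\subsection{Mass coordinates}

We measure mass from the material circle $\rr(t)$:
\[
m(t,r)=\int_{\rr(t)}^r\rho(t,r')\,r'\dd r',\qquad \partial_r=\rho r\,\partial_m .
\]
From now on $\partial_t$ is taken at fixed $m$, so it is the material derivative, and $f^{(j)}=\partial_t^jf$. Set
\[
\xi=r^2,\quad q=ru,\quad W=\rho^\alpha,\quad V=W^{-1/\alpha},\quad E=W^{-1-1/\alpha},\quad F=\Omega_m/E .
\]
The continuity equation gives
\begin{equation}\label{eq:kinematic}
\xi_m=2V,\qquad \xi_t=2q,\qquad q_m=V_t=-\tfrac1\alpha EW_t .
\end{equation}
Since $\alpha W\divg\bu=-W_t$, the two momentum equations read
\[
u_t-r\Omega^2+r(\rho^\gamma)_m=-rW_{mt}-uW_m,\qquad
(\xi\Omega)_t=\tfrac{1+\sigma}2(\xi^2F)_m+\sigma\xi W_m\Omega .
\]
We write them as
\begin{equation}\label{eq:main}
\Omega_m=EF,\qquad F_m=A,\qquad W_{mt}=\Omega^2-B,
\end{equation}
where
\begin{equation}\label{eq:AB}
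\begin{aligned}
A&=\frac2{1+\sigma}\Bigl(\frac{\Omega_t}\xi+\frac{2q\Omega}{\xi^2}-\frac{\sigma W_m\Omega}{\xi}\Bigr)-\frac{4VF}{\xi},\\
B&=\frac{q_t}{\xi}-\frac{q^2}{\xi^2}+\frac{qW_m}{\xi}+(W^{\gamma/\alpha})_m .
\end{aligned}
\end{equation}
With $H=(1+1/\alpha)W_m/W=-E_m/E$, the same equations have the parabolic form
\begin{align}
\frac{2E}{(1+\sigma)\xi}\,\Omega_t-\Omega_{mm}-\Bigl(H+\frac{4V}\xi\Bigr)\Omega_m
&=\frac{2E}{1+\sigma}\Bigl(\frac{\sigma W_m}{\xi}-\frac{2q}{\xi^2}\Bigr)\Omega,\label{eq:par-Omega}\\
\frac{E}{\alpha\xi}\,q_t-q_{mm}-Hq_m
&=\frac E\alpha\Bigl(\Omega^2+\frac{q^2}{\xi^2}-\frac{qW_m}{\xi}-(W^{\gamma/\alpha})_m\Bigr).\label{eq:par-q}
\end{align}

\subsection{Local theory and control away from the layer}

We use the classical local theory in H\"older spaces; see \cite{Nash,Tani}. It rests on Schauder estimates in Lagrangian coordinates and uses only the strong ellipticity of the viscous operator, which holds for both values of $\sigma$.

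\begin{proposition}[Local existence and continuation]\label{prop:local}
Assume \eqref{eq:range}. An admissible datum generates a unique maximal smooth solution with positive density on an interval $[0,T^*)$, and this solution is axisymmetric. If $t_1<T^*$, then admissible data that are close to it in $C^\infty$ generate solutions on $[0,t_1]$, which depend continuously on the data in $C^\infty$. If $T^*<\infty$, then
\[
\|\rho(t)\|_{C^{1,1/2}}+\|1/\rho(t)\|_{L^\infty}+\|\bu(t)\|_{C^{2,1/2}}
\]
is unbounded on $[0,T^*)$.
\end{proposition}

\begin{lemma}[Outer estimates]\label{lem:outer}
Let $\mathcal O=\mathcal D\setminus\{r_-\le|x|\le r_+\}$, and let $d>0$ be such that $r_--2d>0$ and $r_++2d<R$. Consider a smooth axisymmetric solution on $[0,t_1]$ as a function of the initial position $x$. Suppose that $\rho_0$, $1/\rho_0$, $\bu_0$ are bounded by $M_0$ in $C^{10}(\overline{\mathcal O})$, and that $\bu$, $\bu_t$, $\bu_{tt}$ are bounded by $M_0$ on the circles $|x|=r_\pm$. There are $T_0,M_1>0$, depending only on the parameters, $M_0$, a lower bound for $d$ and an upper bound for $r_+$, such that if $t_1\le T_0$, then:
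\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item on $\mathcal O$, the norms in Proposition~\ref{prop:local} and the functions $\rho_t,\bu_t$ are bounded by $M_1$;
\item $|\partial_t^j\bu|\le M_1$ for $j\le4$ on every circle in $\mathcal O$ whose distance from $\{r_-\le|x|\le r_+\}$ lies in $[d,M_0]$ and whose distance from the origin and the wall is at least $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X(t,x)$ be the flow, so that $X_t=\bu$ and $\rho=\rho_0/\det\nabla X$. The momentum equation takes the form
\[
\bu_t=\mathsf a(x,\nabla X)\nabla^2\bu+\mathsf b(x,\nabla X,\nabla^2X)\nabla\bu+\mathsf c(x,\nabla X,\nabla^2X),
\]
and $\mathsf a$ is strongly elliptic when $\nabla X$ is near the identity. Let $Y(t)$ be the parabolic $C^{5/2,5/4}$ norm of $\bu$ on $[0,t]\times\mathcal O$. While $t^{1/2}Y(t)$ is small, $\nabla X-\mathrm{Id}$ and $\nabla^2X$ are small in $C^{1/2,1/4}$. The boundary values are smooth along the circles by symmetry, and they are compatible because they are traces of a smooth solution. The Schauder estimate for the Dirichlet problem \cite[Chapter~VII]{LSU} therefore bounds $Y(t)$ in terms of the listed quantities. A continuity argument gives (a).

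The function $\bu_t$ solves a linear system with the same principal part, whose coefficients and right side are now bounded in $C^{1/2,1/4}$. The local Schauder estimate, which is valid up to $t=0$, bounds $\bu_t$ in $C^{5/2,5/4}$ near the circles in (b). Two repetitions on smaller neighborhoods bound $\partial_t^3\bu$ in this norm, which gives (b).
\end{proof}

\section{The self-similar layer}

For $\beta\in[2,3]$ define
\begin{equation}\label{eq:exponents}
k=\frac{\beta+1}{\alpha-1}\ge2,\qquad b=\beta+k,\qquad\text{so that}\quad b+1=\alpha k,
\end{equation}
and
\[
\tau=T-t,\qquad y=\frac m{\tau^b},\qquad \ell=(\tau^{2b}+m^2)^{1/(2b)}=\tau\jp y^{1/b}.
\]
The function $\ell\asymp\tau+|m|^{1/b}$ is the local time scale at the label $m$. We will often use
\begin{equation}\label{eq:integrals}
\int_0^{|m|}\ell^{\,n-b}\dd m'\lesssim\ell^{\,n}\quad(n>0),\qquad
\int_{|m|}^\infty\ell^{\,n-b}\dd m'\lesssim\ell^{\,n}\quad(n<0).
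\end{equation}

\subsection{The profile}

We look for a solution of \eqref{eq:main} with $A=0$ and constant $B$, in the form
\begin{equation}\label{eq:ansatz}
\bar W=\tau^{b+1}\Phi(y),\qquad\bar\Omega=\Psi(y),\qquad\bar F=\tau^{1+k}/\omega_0,\qquad\bar B=\omega_0^2 .
\end{equation}
Bars always refer to this solution. It solves \eqref{eq:main} provided that
\begin{equation}\label{eq:ode}
\Psi'=\omega_0^{-1}\Phi^{-1-1/\alpha},\qquad by\Phi''-\Phi'=\Psi^2-\omega_0^2,
\qquad(\Phi,\Phi',\Psi)(0)=(1,0,\omega_0).
\end{equation}

\begin{lemma}[Existence of the profile]\label{lem:profile}
There is $\omega_0>0$, depending only on $\alpha$, such that for each $\beta\in[2,3]$ problem \eqref{eq:ode} has a smooth solution on $\R$, continuous in $\beta$. The function $\Psi$ increases from $\omega_->0$ to $\omega_+<\infty$, and
\begin{equation}\label{eq:Phi}
\Phi\asymp\jp y^{1+1/b},\qquad|\partial_y^n\Phi|\le C_n\jp y^{1+1/b-n},\qquad
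0\le\frac{y\Phi'}{\Phi}\xrightarrow[|y|\to\infty]{}1+\frac1b .
\end{equation}
The constants are uniform in $\beta$.
\end{lemma}

\begin{proof}
Put $G=2(\Psi/\omega_0)\Phi^{-1-1/\alpha}$. Given the initial values, the second equation is equivalent to $by\Phi'''+(b-1)\Phi''=G$, and hence to
\begin{equation}\label{eq:volterra}
\Phi''(y)=\frac1b\int_0^1\theta^{-1/b}G(\theta y)\dd\theta .
\end{equation}
Together with the first equation this is a Volterra system. It has a unique local solution by contraction, which is smooth and depends continuously on $\beta$.

Consider an interval around $0$ on which $|\Psi-\omega_0|\le\omega_0/2$. There
\[
\Phi^{-1-1/\alpha}\le G\le3\Phi^{-1-1/\alpha}.
\]
Hence $\Phi$ is convex, $\Phi\ge1$, and $\Phi''\le3/(b-1)\le1$. For $|y|\le1$ it follows that $\Phi\le2$, $G\ge1/4$ and $\Phi''\ge1/(4b)$. By convexity $\Phi\ge c\jp y$, with $c$ independent of $\omega_0$ and $\beta$. Therefore $|\Psi-\omega_0|\le C/\omega_0$. If $\omega_0$ is large, this is less than $\omega_0/4$, and the solution is global.

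By \eqref{eq:volterra},
\[
|y|^{1-1/b}\Phi''(y)=\frac1b\Bigl|\int_0^y|y'|^{-1/b}G(y')\dd y'\Bigr| .
\]
The right side increases with $|y|$ to finite positive limits as $y\to\pm\infty$. Integrating twice gives \eqref{eq:Phi} for $n\le2$. Differentiating \eqref{eq:ode} gives it for larger $n$.
\end{proof}

\subsection{Selection of the exponent}

\begin{lemma}[The width of the layer]\label{lem:selection}
There is $\beta\in(2,3)$ such that
\begin{equation}\label{eq:selection}
\int_\R\bar V^{(3)}\dd m=0\qquad\text{for all }t<T .
\end{equation}
Moreover, $\bar\Omega^{(1)}$ and $\bar\Omega^{(2)}$ tend to zero as $|m|\to\infty$.
\end{lemma}

\begin{proof}
All constants are uniform for $\beta\in[2,3]$. We have $\bar W\asymp\ell^{b+1}$ and $\bar W_{mt}=\bar\Omega^2-\omega_0^2$, so $\bar W^{(1)}=O(\ell^b)$. For $\pm m\ge0$,
\[
\bar\Omega=\omega_\pm-\bar F\int_m^{\pm\infty}\bar E\dd m',\qquad\bar E\asymp\ell^{-b-1-k}.
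\]
We differentiate this identity in time, use \eqref{eq:integrals}, and integrate $\bar W_m^{(j+1)}=(\bar\Omega^2)^{(j)}$ from $m=0$. First for $j=1$ and then for $j=2$, this yields
\begin{equation}\label{eq:wake}
\bar\Omega^{(j)}=O(\tau^{1+k-j}\ell^{-1-k}),\qquad
\bar W^{(j+1)}=O(\tau^{1+k-j}\ell^{\,b-1-k}).
\end{equation}

By scaling it suffices to take $\tau=1$. For $\pm m\ge1$ we have $\pm(\bar\Omega^2-\omega_0^2)\ge c>0$. Thus $\bar W^{(1)}$ is positive and comparable to $|m|$ for large $|m|$. Expand $\bar V^{(2)}$ and $\bar V^{(3)}$ by the chain rule. By \eqref{eq:wake} and $k>1$, the terms containing only $\bar W^{(1)}$ dominate, and for large $|m|$
\begin{equation}\label{eq:tails}
\bar V^{(2)}\asymp|m|^{-1+(\beta-2)/b},\qquad-\bar V^{(3)}\asymp|m|^{-1-(3-\beta)/b}.
\end{equation}
So $J(\beta)=\int_\R\bar V^{(3)}\dd m$ is continuous on $[2,3)$ and tends to $-\infty$ as $\beta\uparrow3$.

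For $\beta=2$ we have $k+2=b$. Hence $\bar V^{(2)}=\tau^{-b}Q(y)$ for some $Q$, and $\bar V^{(3)}=b\tau^{-b-1}(yQ)'$. By \eqref{eq:tails},
\[
J(2)=b\lim_{Y\to\infty}Y\bigl(Q(Y)+Q(-Y)\bigr)>0 .
\]
The intermediate value theorem concludes the proof.
\end{proof}

We fix this $\beta$. Then $k>2$ by \eqref{eq:range}. We also fix $\eta$ with
\begin{equation}\label{eq:eta}
0<2\eta<\min\{\beta-2,\,3-\beta\}.
\end{equation}

\section{A priori estimates in the layer}

The layer is the mass interval $I=[-m_1,m_1]$, where $m_1=\ell_1^{\,b}$. We first choose $\ell_1$ small, and then $T\le\ell_1$ small depending on $\ell_1$ and on the background datum. Thus $\tau\le\ell\le2\ell_1<1$ on $I$. The constants in $\lesssim$, $\asymp$, $O(\cdot)$ and $C$ do not depend on $\ell_1$ or $T$. Constants denoted by $M$ may depend on $\ell_1$ and the background, but not on $T$.

\subsection{State variables and bootstrap assumptions}

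The \emph{state} at time $t$ consists of the function $W$ and the seven numbers
\[
(g_1,\dots,g_7)=\bigl(W,\,W_m,\,W^{(1)},\,W^{(2)},\,\Omega,\,F,\,B\bigr)\big|_{m=0}.
\]
Their profile values are constant multiples of $\tau^{n_i}$, where
\[
(n_1,\dots,n_7)=(b+1,\,1,\,b,\,b-1,\,0,\,1+k,\,0).
\]
Let $0\le\chi(m)\le1$ be smooth, supported in the interior of $I$, and equal to $1$ for $|m|\le m_1/2$. The normalized deviation from the profile is $z=(h,c)$, with
\begin{equation}\label{eq:z}
h(y)=\tau^{b-1}\chi(m)\,(W-\bar W)_{mm},\qquad c_i=\tau^{-n_i}(g_i-\bar g_i).
\end{equation}
It lies in the Banach space $\X$ of pairs $(h,c)\in C(\R)\times\R^7$ such that $\jp y^{(b-1-2\eta)/b}h\to0$ at infinity, with the norm
\[
\|z\|=\sup_y\jp y^{(b-1-2\eta)/b}|h(y)|+|c| .
\]

Put $A_j=A^{(j)}$ for $j=0,1,2$. Put $B_0=B-g_7$ and $B_j=B^{(j)}$ for $j=1,2$. The bootstrap assumptions are
\begin{align}
&|(W-\bar W)_{mm}|\le\ell^{\,1-b+\eta}\ \text{ on }I,\qquad|c|\le\tau^\eta;\tag{H1}\label{H1}\\
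&|A_j|\le\ell^{\,1-\beta-j+2\eta},\qquad|B_j|\le\ell^{-j+2\eta}\ \text{ on }I\quad(j=0,1,2);\tag{H2}\label{H2}\\
&|\Omega^{(1)}|,\ |\Omega^{(2)}|,\ |\Omega^{(3)}|,\ |q^{(2)}|,\ |q^{(3)}|\le1\ \text{ at }m=\pm m_1.\tag{H3}\label{H3}
\end{align}
Integrating \eqref{H1} gives
\begin{equation}\label{eq:Wclose}
|W-\bar W|\lesssim\ell^{\,b+1+\eta},\qquad|W_m-\bar W_m|\lesssim\ell^{\,1+\eta},
\end{equation}
so $W\asymp\ell^{b+1}$ when $\ell_1$ is small.

\subsection{Expansion around the profile}

Differentiating \eqref{eq:main} in time gives, for $j=0,1,2$,
\begin{equation}\label{eq:jets}
\partial_mF^{(j)}=A_j,\qquad\partial_m\Omega^{(j)}=(EF)^{(j)},\qquad
\partial_mW^{(j+1)}=(\Omega^2)^{(j)}-\delta_{j0}\,g_7-B_j .
\end{equation}
We regard \eqref{eq:jets} as a system at one fixed time. The functions $F^{(j)},\Omega^{(j)},W^{(j+1)}$ are the unknowns, and expressions such as $(EF)^{(j)}$ or $V^{(j)}$ are expanded by the chain rule. The data are the state, the \emph{remainders} $A_j,B_j$, and the five \emph{boundary numbers}
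\[
\Omega^{(1)}(\pm m_1),\qquad\Omega^{(2)}(\pm m_1),\qquad\int_IV^{(3)}\dd m .
\]
For a solution of \eqref{eq:ns} the last number equals $q^{(2)}(m_1)-q^{(2)}(-m_1)$.

The system is solved by quadratures, successively for $j=0,1,2$. The functions $F^{(j)}$, $\Omega$ and $W^{(j+1)}$ are integrated from $m=0$, while $\Omega^{(1)}$ and $\Omega^{(2)}$ are integrated from the nearer endpoint of $I$. The three constants of integration that are not part of the state are given by
\begin{equation}\label{eq:constants}
\begin{aligned}
F^{(j)}(0)\int_IE&=\Omega^{(j)}\Big|_{-m_1}^{m_1}-\int_I\bigl\{(EF)^{(j)}-EF^{(j)}(0)\bigr\}\qquad(j=1,2),\\
W^{(3)}(0)\int_IE&=-\alpha\int_IV^{(3)}+\int_I\bigl\{\alpha V^{(3)}+EW^{(3)}(0)\bigr\}.
\end{aligned}
\end{equation}
In each line the unknown constant cancels inside the braces, which therefore contain only quantities already computed.

The \emph{reduced system} is the same set of formulas on $\R$ instead of $I$, with zero remainders and zero boundary numbers. The profile solves it, by Lemma~\ref{lem:selection}. For $z=(h,c)\in\X$, we write $\D f=\D f[z]$ for the linearization of a quantity $f$ of the reduced system at the profile, in the direction
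\begin{equation}\label{eq:DW}
\D W=\tau^{b+1}\Bigl(c_1+c_2y+\int_0^y\!\!\int_0^{y'}h\Bigr),\qquad\D g_i=\tau^{n_i}c_i .
\end{equation}
With $z$ given by \eqref{eq:z}, we say that $f$ has \emph{weight} $n$ if
\begin{equation}\label{eq:weight}
|\bar f|\lesssim\ell^n\ \text{ and }\ |\D f|\lesssim\ell^{\,n+\eta}\ \text{ on }\R,\qquad
|f-\bar f-\D f|\lesssim\ell^n(\ell/\ell_1)^{2\eta}\ \text{ on }I .
\end{equation}
For a number, $\ell$ is replaced by $\tau$. A quantity of weight $n$ is $O(\ell^n)$ on $I$.

\begin{lemma}[Expansion of the time derivatives]\label{lem:expansion}
Suppose that \eqref{H1} and \eqref{H2} hold at some time, and that the boundary numbers have modulus at most $2$. Then the solution of \eqref{eq:jets} has the following weights:
\[
\begin{array}{c|cccc|ccc}
f&W^{(j)}&W_m^{(j)}&V^{(j)}&E^{(j)}&F^{(j)}&\Omega^{(j)}&\Omega_m^{(j)}\\\hline
n&b+1-j&1-j&-k-j&-b-1-k-j&1+k-j&-j&-b-j
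\end{array}
\]
Here $j\le3$ in the first four columns and $j\le2$ in the last three. Moreover, for arbitrary $z\in\X$, the integrals defining $\D f[z]$ converge, and
\begin{equation}\label{eq:Dbound}
|\D f[z]|\lesssim\|z\|\,\ell^n(\ell/\tau)^{2\eta}\quad\text{on }\R .
\end{equation}
\end{lemma}

\begin{proof}
We use four rules.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=2.8em]
\item Weights add under multiplication. If $f$ has weight $n$ and $f\asymp\bar f\asymp\ell^n$, then $f^\kappa$ has weight $\kappa n$.
\item A number of weight $n\ge0$ is a function of weight $n$.
\item If $n+b>0$, then $\int_0^mf$ has weight $n+b$.
\item If $n+b<-2\eta$, then $\int_m^{\pm m_1}f$ has weight $n+b$ for $\pm m\ge0$. Moreover, $\int_If$ and $\int_0^mf$ are numbers of weight $n+b$, the latter uniformly in $m$.
\end{enumerate}
Rule (R1) is Taylor's formula, since quadratic terms have relative size $O((\ell/\ell_1)^{2\eta})$. Rule (R2) follows from $\tau\le\ell$, and (R3) and (R4) follow from \eqref{eq:integrals}. In (R4), the integrals of $\bar f$ and $\D f$ run to $\pm\infty$. Their tails beyond $\pm m_1$ are $O(\ell_1^{\,n+b})$, which is $O(\ell^{\,n+b}(\ell/\ell_1)^{2\eta})$ on $I$.

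We have $\D W=W-\bar W$ for $|m|\le m_1/2$, and $\ell\asymp\ell_1$ on the rest of $I$. Hence \eqref{H1} shows that $W$, $W_m$ and $g_i$ have weights $b+1$, $1$ and $n_i$. By (R1) and (R4), $V$ and $E$ have the stated weights, and the number $(\int_IE)^{-1}\asymp\tau^{1+k}$ has weight $1+k$.

The remainders and the boundary numbers contribute only to the last term of \eqref{eq:weight}. Indeed, \eqref{H2} gives
\[
\int_0^mA_j=O(\ell^{\,1+k-j+2\eta}),\qquad B_j=O(\ell^{-j+2\eta}),
\]
and a bounded number is $O(\ell^n(\ell/\ell_1)^{2\eta})$ whenever $n\le-2\eta$.

For $j=0$, it follows that $F$ has weight $1+k$. Next,
\[
\Omega=g_5+g_6\int_0^mE+O(\ell^{2\eta})
\]
has weight $0$ by (R4) and (R2). Then $W_m^{(1)}$ has weight $0$, and $W^{(1)}$ has weight $b$ by (R3).

Let $j\in\{1,2\}$, and assume the result for the quantities already computed. By (R1), $V^{(j)}$ and $E^{(j)}$ have the stated weights, and the first brace in \eqref{eq:constants} has weight $-b-j$. By (R4), $F^{(j)}(0)$ has weight $1+k-j>0$, and so does $F^{(j)}$. Therefore $\Omega_m^{(j)}$ has weight $-b-j$. By (R4), $\Omega^{(j)}$ has weight $-j$, and then so does $W_m^{(j+1)}$. By (R3), $W^{(j+1)}-W^{(j+1)}(0)$ has weight $b-j$.

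The constant $W^{(2)}(0)=g_4$ has weight $b-1$. The second brace in \eqref{eq:constants} has weight $-k-3$, and $-k-3+b=\beta-3<-2\eta$. So (R4) applies, and $W^{(3)}(0)$ has weight $\beta-3+1+k=b-2$. This completes the table.

For general $z\in\X$, estimate \eqref{eq:Dbound} holds for $W$, $W_m$ and $g_i$ by the definition of the norm. The four rules preserve it, so the same induction proves it in general.
\end{proof}

\subsection{Bounds for the remainders}

The next lemma also concerns one fixed time. Let $\hat A_j,\hat B_j$ be the expressions obtained from \eqref{eq:AB} by the chain rule, with $\xi^{(j+1)}=2q^{(j)}$. Thus $\hat A_j=A_j$ and $\hat B_j=B_j$ for a solution of \eqref{eq:ns}.

\begin{lemma}[Structure of the remainders]\label{lem:remainders}
In the setting of Lemma~\ref{lem:expansion}, suppose that $\xi_m=2V$ and $q^{(j)}_m=V^{(j+1)}$ for $j\le2$. Suppose also that $|q^{(2)}(\pm m_1)|\le1$, and that at $m=0$ we have $|\xi-r_0^2|\le r_0^2/2$, $|q|\le1$ and $B=g_7$. Then
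\begin{gather}
\xi\asymp1,\qquad q,\ q^{(1)}=O(1),\qquad q^{(2)}=O(\ell^{\,\beta-3}),\qquad B_m=O(\ell^{\,\beta-2-b}),\label{eq:qbounds}\\
\hat A_j=\frac{2\,\Omega^{(j+1)}}{(1+\sigma)\xi}+O(\ell^{-j})\quad(j\le2),\qquad
\hat B_j=\frac{q^{(j+1)}}{\xi}+O(\ell^{\,1-j})\quad(j=1,2).\label{eq:ABleading}
\end{gather}
If in addition $\Omega^{(3)}=O(\ell^{-3})$ and $q^{(3)}=O(\ell^{\,\beta-4})$, then for $j=0,1,2$
\begin{equation}\label{eq:ABsharp}
\hat A_j=O(\ell^{-1-j}),\qquad\hat B_j=O(\ell^{\,\beta-2-j}).
\end{equation}
These bounds improve \eqref{H2} by the factor $C\ell_1^{\,\beta-2-2\eta}$.
\end{lemma}

\begin{proof}
By \eqref{eq:integrals}, the functions $\xi$, $q$, $q^{(1)}$ differ from their values at $m=0$ by $O(\ell^\beta)$, $O(\ell^{\beta-1})$, $O(\ell^{\beta-2})$, respectively. The identity $B(0)=g_7$ bounds $q^{(1)}(0)$. Integrating $V^{(3)}$ from the nearer endpoint gives $q^{(2)}=O(\ell^{\beta-3})$.

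Since $\gamma\ge\alpha$, the pressure satisfies $(W^{\gamma/\alpha})_m^{(j)}=O(\ell^{1-j})$ for $j\le3$, and $(W^{\gamma/\alpha})_{mm}=O(\ell^{1-b})$. The largest term of $B_m$ is $V^{(2)}/\xi=O(\ell^{-k-2})=O(\ell^{\beta-2-b})$. This proves \eqref{eq:qbounds} and, after integration, the bound for $\hat B_0$.

Finally, $(VF)^{(j)}$, $(W_m\Omega)^{(j)}$ and $(qW_m)^{(j)}$ are $O(\ell^{1-j})$, while $(q\Omega)^{(j)}=O(\ell^{-j})$ and $\xi^{(1)},\xi^{(2)}=O(1)$. The product rule gives \eqref{eq:ABleading}, and \eqref{eq:ABsharp} follows.
\end{proof}

\subsection{The maximum principle for third derivatives}

\begin{proposition}[Top-order bounds]\label{prop:third}
Let a smooth solution satisfy \eqref{H1}--\eqref{H3} on $[0,t_1]$, where $t_1<T$. Assume that at $t=0$ we have $\Omega^{(3)}=q^{(3)}=0$ on $I$, and $\xi=r_0^2$, $q=0$ at $m=0$. Then Lemma~\ref{lem:remainders} applies at all times in $[0,t_1]$, and
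\[
|\Omega^{(3)}|\lesssim\ell^{-3},\qquad|q^{(3)}|\lesssim\ell^{\,\beta-4}\qquad\text{on }[0,t_1]\times I .
\]
In particular, \eqref{eq:ABsharp} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: preliminary bounds.}
At $m=0$, the equations $\xi_t=2q$ and $B=g_7$ form a system of ordinary differential equations for $(\xi,q)$. Its coefficients are bounded by \eqref{H1}. Hence
\begin{equation}\label{eq:circle}
|\xi(t,0)-r_0^2|+|q(t,0)|\lesssim T,
\end{equation}
and Lemmas~\ref{lem:expansion} and \ref{lem:remainders} apply. By \eqref{H2} and \eqref{eq:ABleading},
\begin{equation}\label{eq:weak}
\Omega^{(3)}=O(\ell^{-1-\beta+2\eta}),\qquad q^{(3)}=O(\ell^{-2+2\eta}).
\end{equation}

\smallskip\noindent
\emph{Step 2: a barrier.}
Let $\mathcal P_1$ and $\mathcal P_2$ be the operators on the left of \eqref{eq:par-Omega} and \eqref{eq:par-q}. Each has the form $\mathcal P=\kappa\,\partial_t-\partial_m^2-\mathsf h\,\partial_m$ with $\kappa>0$. By \eqref{eq:Wclose} and $mV=O(\ell^\beta)$,
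\[
m\mathsf h=\Bigl(1+\frac1\alpha\Bigr)\frac{y\Phi'}{\Phi}+O(\ell_1^\eta).
\]
By \eqref{eq:Phi}, the first term is nonnegative and tends to $1+(1+k)/b$ as $|y|\to\infty$.

Let $n\in\{3,\,4-\beta\}$. Since $k>2$, we have $0<n<1+k$. Set
\[
\psi_n=Z^{-n/(2b)},\qquad Z=K^2\tau^{2b}+m^2 .
\]
Then $\partial_t\psi_n\ge0$, and therefore
\[
\mathcal P\psi_n\ge\frac{n\psi_n}{bZ}\Bigl[1+m\mathsf h-\Bigl(2+\frac nb\Bigr)\frac{m^2}Z\Bigr].
\]
Choose $Y$ large and $\ell_1$ small, so that the bracket is at least $(1+k-n)/(2b)$ for $|y|\ge Y$. Then choose $K$ large, so that it is at least $1/2$ for $|y|\le Y$. The numbers $Y$ and $K$ do not depend on $\ell_1$. Thus
\begin{equation}\label{eq:barrier}
\psi_n\asymp\ell^{-n},\qquad\mathcal P\psi_n\gtrsim\ell^{-n-2b}.
\end{equation}

\smallskip\noindent
\emph{Step 3: the angular velocity.}
Differentiate \eqref{eq:par-Omega} three times in $t$. Note that $E$ has weight $\beta-1-2b$ and that $\xi^{(3)}=O(\ell^{\beta-3})$. For $1\le i\le3$, the commutator terms satisfy
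\[
(H+4V/\xi)^{(i)}\,\Omega_m^{(3-i)}=O(\ell^{-3-2b}),\qquad
(E/\xi)^{(i)}\,\Omega^{(4-i)}=O(\ell^{-3-2b+2\eta}),
\]
where \eqref{eq:weak} is used for $i=1$. The third derivative of the right side is bounded by
\[
C\ell^{\,\beta-1-2b}\bigl(\ell^{-3}+|\Omega^{(3)}|+|q^{(3)}|\bigr)\lesssim\ell^{-3-2b}.
\]
Hence $|\mathcal P_1\Omega^{(3)}|\lesssim\ell^{-3-2b}$. On the parabolic boundary, $|\Omega^{(3)}|\le1\lesssim\psi_3$ by \eqref{H3} and the initial condition. By \eqref{eq:barrier} and the maximum principle, $|\Omega^{(3)}|\le C\psi_3$.

\smallskip\noindent
\emph{Step 4: the radial velocity.}
Differentiate \eqref{eq:par-q} three times. For $1\le i\le3$, both
\[
H^{(i)}q_m^{(3-i)}=H^{(i)}V^{(4-i)}\qquad\text{and}\qquad(E/\xi)^{(i)}q^{(4-i)}
\]
are $O(\ell^{\beta-4-2b})$, by Lemma~\ref{lem:expansion}, \eqref{eq:qbounds} and \eqref{eq:weak}. By Step~3, the same bound holds for the third derivative of the right side. Comparison with $C\psi_{4-\beta}$ completes the proof.
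\end{proof}

\section{Formation of interior vacuum in finite time}

\subsection{The linearized layer dynamics}

By \eqref{eq:main}, the state evolves according to
\begin{equation}\label{eq:state}
\begin{gathered}
\partial_tW_{mm}=2\Omega\Omega_m-B_m,\\
(\dot g_1,\dots,\dot g_7)=\bigl(W^{(1)},\,W_m^{(1)},\,W^{(2)},\,W^{(3)},\,\Omega^{(1)},\,F^{(1)},\,B_1\bigr)\big|_{m=0}.
\end{gathered}
\end{equation}
We use the time $s=-\log\tau$, which starts at $s_0=-\log T$. For $z=(h,c)$ define
\[
\Lin z=\Bigl(-(b-1)h-byh_y+\tau^b\,\D(2\Omega\Omega_m)[z],\ \ \bigl(n_ic_i+\tau^{1-n_i}\,\D\dot g_i[z]\bigr)_{i\le7}\Bigr),
\]
with $\D\dot g_7=0$. By scaling, $\Lin$ does not depend on $\tau$. In the reduced system $\Omega\Omega_m=\Omega EF$ with $F=g_6$ independent of $m$. So \eqref{eq:Dbound} gives the improved decay
\begin{equation}\label{eq:Kdecay}
|\D(2\Omega\Omega_m)[z]|\lesssim\|z\|\,\ell^{-b}(\tau/\ell)^{1+k-2\eta}.
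\end{equation}

We use the following standard fact \cite[Sections~IV.2 and V.3]{EN}. Let $\Lin_0$ generate a strongly continuous semigroup with $\|e^{s\Lin_0}\|\le e^{-2\eta s}$, and let $\mathcal K$ be compact. Then, for each $\eta'<2\eta$, the spectrum of $\Lin_0+\mathcal K$ in $\{\operatorname{Re}\ge-\eta'\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace, the semigroup has norm $O(e^{-\eta's})$.

\begin{lemma}[Finitely many unstable directions]\label{lem:linear}
The operator $\Lin$ generates a strongly continuous semigroup on $\X$. There are $\eta'\in(\eta,2\eta)$ and a finite-dimensional space $\mathcal E\subset C_c^\infty(\R)\times\R^7$ with the following property. To each continuous $f:[s_0,\infty)\to\X$ with $\|f(s)\|\le Me^{-2\eta s}$ there corresponds $\mathcal Gf\in\mathcal E$, given by \eqref{eq:G} below, such that $\|\mathcal Gf\|\le CMT^{2\eta}$ and the mild solution of
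\[
\partial_sz=\Lin z+f,\qquad z(s_0)=\mathcal Gf,
\]
satisfies $\|z(s)\|\le CMT^{2\eta-\eta'}e^{-\eta's}$.
\end{lemma}

\begin{proof}
Let $\Lin_0(h,c)=(-(b-1)h-byh_y,\,-2\eta c)$. It generates the semigroup
\[
(h,c)\longmapsto\bigl(e^{-(b-1)s}h(e^{-bs}\,\cdot),\ e^{-2\eta s}c\bigr),
\]
whose norm is at most $e^{-2\eta s}$, because $\jp y\le e^{bs}\jp{e^{-bs}y}$.

The operator $\mathcal K=\Lin-\Lin_0$ is bounded, by \eqref{eq:Dbound}. On the unit ball of $\X$, its function component has a locally bounded derivative, since $\D W$ is locally bounded in $C^2$. By \eqref{eq:Kdecay}, this component decays faster than the weight of $\X$ requires. So $\mathcal K$ is compact by the Arzel\`a--Ascoli theorem.

Choose $\eta'\in(\eta,2\eta)$ such that $\Lin$ has no spectrum on $\{\operatorname{Re}=-\eta'\}$. Let $P$ be the finite-rank spectral projection for the spectrum to the right of this line. For $s\ge0$,
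\[
\|e^{s\Lin}(1-P)\|\le Ce^{-\eta's},\qquad\|e^{-s\Lin}P\|\le Ce^{\eta's}.
\]
Since $C_c^\infty(\R)\times\R^7$ is dense in $\X$, it contains a subspace $\mathcal E$ that $P$ maps isomorphically onto $P\X$. Set
\begin{equation}\label{eq:G}
\mathcal Gf=-(P|_{\mathcal E})^{-1}\int_{s_0}^\infty e^{(s_0-s')\Lin}Pf(s')\dd s' .
\end{equation}
Then $Pz(s)=-\int_s^\infty e^{(s-s')\Lin}Pf(s')\dd s'=O(Me^{-2\eta s})$. Duhamel's formula gives the asserted bound for $(1-P)z$.
\end{proof}

\subsection{Prepared initial data}

Let $\mathcal B=\{z_0\in\mathcal E:\|z_0\|\le T^{\eta'}\}$.

\begin{proposition}[Construction of the data]\label{prop:data}
If $\ell_1$ and then $T$ are small, there is a family of admissible data, depending continuously in $C^\infty$ on $z_0\in\mathcal B$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item The data equal $(\rho^\circ,\bu^\circ)$ for $|r-r_0|\ge\varepsilon$. On the labels $|m|\ge m_1/4$, the functions $\rho_0$, $1/\rho_0$, $\bu_0$ are bounded in every $C^n$, uniformly in $T$ and $z_0$.
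\item The solution satisfies $z(s_0)=z_0$ and the initial conditions of Proposition~\ref{prop:third}.
\item At $t=0$, the quantities in \eqref{H3} vanish, and \eqref{H1}, \eqref{H2} hold with their right sides multiplied by $1/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed point for the remainders.}
Work at $\tau=T$. Define the state by $W=\bar W+\D W[z_0]$ and $g_i=\bar g_i+\D g_i[z_0]$, as in \eqref{eq:DW}. The functions $h$ in $\mathcal E$ have a common compact support, on which $\chi(T^by)=1$ for small $T$. Thus \eqref{eq:z} returns $z_0$, and \eqref{H1} holds with the additional factor $CT^{\eta'-\eta}$.

The continuous sextuples $(A_j,B_j)_{j\le2}$ satisfying \eqref{H2} form the unit ball of a weighted supremum space. Given such a sextuple, solve \eqref{eq:jets} with zero boundary numbers, and set
\begin{gather*}
\xi=r_0^2+2\int_0^mV,\qquad q=\int_0^mV^{(1)},\qquad q^{(1)}=q_*+\int_0^mV^{(2)},\\
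q^{(2)}=\int_{-m_1}^mV^{(3)},\qquad q^{(3)}=\Omega^{(3)}=0 .
\end{gather*}
Here $q_*=r_0^2\bigl(g_7-(W^{\gamma/\alpha})_m(0)\bigr)$, so that $B(0)=g_7$. Note that $q^{(2)}(\pm m_1)=0$. By Lemma~\ref{lem:remainders}, the map
\[
(A_j,B_j)\longmapsto(\hat A_j,\hat B_j)
\]
sends the unit ball into the ball of radius $C\ell_1^{\,\beta-2-2\eta}$.

This map is polynomial, because we divide only by $\xi$, $\int_IE$ and powers of $W$, all of which are fixed. The bound just used holds equally for complex sextuples. By Cauchy's estimate, the derivative of the map is $O(\ell_1^{\,\beta-2-2\eta})$ on the ball of radius $1/2$. For small $\ell_1$ it therefore has a real fixed point of norm at most $1/4$, which depends continuously on $z_0$.

\smallskip\noindent
\emph{Step 2: smoothness and extension.}
At the fixed point, the twelve functions $F^{(j)},\Omega^{(j)},W^{(j+1)},q^{(j)}$, $j\le2$, solve a closed first-order system in $m$. Indeed, the derivatives $W^{(1)}_m$ and $W^{(2)}_m$ that occur in $\hat A_j,\hat B_j$ are eliminated successively by \eqref{eq:jets}. The coefficients depend smoothly on $W$, $W_m$ and $\xi$. So these functions are smooth on $I$ and continuous in $z_0$ in $C^\infty$. On $m_1/4\le|m|\le m_1$, the function $W$ is bounded in every $C^n$ uniformly in $T$ and $z_0$, by \eqref{eq:Phi}. Hence the same is true of the twelve functions.

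The map $r=\sqrt\xi$ sends $I$ onto an interval whose endpoints are at distance comparable to $\ell_1^\beta$ from $r_0$. For small $\ell_1$ it lies in $\{|r-r_0|<\varepsilon/2\}$. Extend $\log\rho$, $u$, $\Omega$ across its endpoints by Seeley's linear extension operator \cite{Seeley}, using only their values on $|m|\ge m_1/2$. Join them to the background by a fixed cutoff that equals $1$ for $|r-r_0|\le\varepsilon/2$ and is supported in $|r-r_0|<\varepsilon$. This gives (a).

\smallskip\noindent
\emph{Step 3: identification of the time derivatives.}
The equations \eqref{eq:kinematic}--\eqref{eq:AB} determine $W_t$, $q_t$, $\Omega_t$ locally from the data, and their time derivatives determine the higher derivatives in turn. The functions of Step~1 satisfy these equations and their first two formal time derivatives on $I$. By induction on the order, they are the actual time derivatives of the solution at $t=0$. This proves (b) and (c).
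\end{proof}

\subsection{Trapping near the profile}

For $z_0\in\mathcal B$, consider the solution with the data of Proposition~\ref{prop:data}. Let $\mathcal N(t;z_0)$ be the least number such that \eqref{H1}--\eqref{H3} hold on $[0,t]$ with their right sides multiplied by $\mathcal N$. It is nondecreasing in $t$. It is continuous in $(t,z_0)$ as long as $t<T$ and the solution exists.

\begin{lemma}[Consequences of the bootstrap assumptions]\label{lem:consequences}
Let $\ell_1$ and then $T$ be small. As long as $t<T$ and $\mathcal N\le1$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item \eqref{H2} and \eqref{H3} hold with their right sides multiplied by $1/4$.
\item The solution does not break down, and Lemma~\ref{lem:outer} applies on the labels $|m|>m_1/2$.
\item The function $f=\partial_sz-\Lin z$ satisfies $\|f(s)\|\le Me^{-2\eta s}$.
\end{enumerate}
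\end{lemma}

\begin{proof}
Proposition~\ref{prop:third} improves \eqref{H2}. At $m=\pm m_1/2$, Lemmas~\ref{lem:expansion} and \ref{lem:remainders} bound $\bu$, $\bu_t$, $\bu_{tt}$ by $M$. By Proposition~\ref{prop:data}(a), we may apply Lemma~\ref{lem:outer} with constants independent of $T$ and $z_0$. It bounds the time derivatives of $q$ and $\Omega$ up to order four at $m=\pm m_1$. The quantities in \eqref{H3} vanish initially, so they are at most $MT$. This proves (a).

Let $t\le t_1<T$. On $I$, we have bounds depending on $T-t_1$ for $W^{\pm1}$, $W_m$, $W_{mm}$, and for $W_{mmt}$ by \eqref{eq:state}. Differentiating $q_m=V_t$ and $\Omega_m=EF$ twice in $m$, and using $F_m=A$, we obtain bounds for $q$ and $\Omega$ in $C^3(I)$. Together with Lemma~\ref{lem:outer} and Proposition~\ref{prop:local}, this proves (b).

For (c), subtract the equations of the profile from \eqref{eq:state}. By Lemma~\ref{lem:expansion} and \eqref{H2}, the seven scalar components of $f$ are $O((\tau/\ell_1)^{2\eta})$. By Lemma~\ref{lem:expansion} and \eqref{eq:qbounds},
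\begin{equation}\label{eq:Wmm}
\partial_t(W-\bar W)_{mm}=\D(2\Omega\Omega_m)[z]+O\bigl(\ell^{-b}(\ell/\ell_1)^{2\eta}\bigr)\qquad\text{on }I .
\end{equation}
The function component of $f$ equals
\[
\tau^b\bigl[\chi\,\partial_t(W-\bar W)_{mm}-\D(2\Omega\Omega_m)[z]\bigr].
\]
Where $\chi\ne1$ we have $\ell\gtrsim\ell_1$, and $\D(2\Omega\Omega_m)=O(\ell^{-b+\eta})$. So this component is $O(\tau^b\ell^{-b}(\ell/\ell_1)^{2\eta})$ on all of $\R$. After multiplication by the weight $(\ell/\tau)^{b-1-2\eta}$, it is $O((\tau/\ell)(\tau/\ell_1)^{2\eta})$. This proves (c).
\end{proof}

\begin{proposition}[A trapped solution]\label{prop:trapping}
If $\ell_1$ and then $T$ are small, there is $z_0\in\mathcal B$ whose solution exists on $[0,T)$ and satisfies \eqref{H1}--\eqref{H3} there.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the data.}
Let $t_1(z_0)$ be the first time at which $\mathcal N=1$, or $T$ if there is none. By Lemma~\ref{lem:consequences}(b), the solution exists on $[0,t_1)$, and slightly beyond $t_1$ if $t_1<T$. Let $\zeta:\R\to[0,1]$ be continuous, with $\zeta=1$ on $(-\infty,1/2]$ and $\zeta=0$ on $[3/4,\infty)$. Define
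\[
\tilde f(s;z_0)=\zeta\bigl(\mathcal N(t;z_0)\bigr)f(s;z_0)\quad\text{for }t<t_1(z_0),
\qquad\tilde f(s;z_0)=0\quad\text{for }t\ge t_1(z_0).
\]
For fixed $s$, this is continuous in $z_0$. If $t<t_1(z_0)$, continuity follows from Proposition~\ref{prop:local}. If $t\ge t_1(z_0)$, nearby solutions have $\mathcal N>3/4$ by the time $t_1(z_0)$, so their $\tilde f(s)$ vanishes as well.

Since $\|\tilde f\|\le Me^{-2\eta s}$, dominated convergence in \eqref{eq:G} shows that $z_0\mapsto\mathcal G\tilde f(\cdot\,;z_0)$ is continuous. It maps $\mathcal B$ into itself once $CMT^{2\eta}\le T^{\eta'}$. By Brouwer's theorem it has a fixed point $z_0$.

\smallskip\noindent
\emph{Step 2: the solution does not leave.}
Suppose that $\mathcal N(\cdot\,;z_0)$ reaches $1/2$ at a first time $t_2<T$. On $[0,t_2]$ we have $\tilde f=f$, so $z$ coincides with the mild solution of Lemma~\ref{lem:linear} with source $\tilde f$. For small $T$, this gives $\|z\|\le\tau^{\eta'}$. In particular,
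\[
|c|\le T^{\eta'-\eta}\tau^\eta .
\]
By \eqref{eq:Wmm} and \eqref{eq:Kdecay}, we have $|\partial_t(W-\bar W)_{mm}|\le M\ell^{\,\eta'-b}$ on $I$. At fixed $m$,
\[
\int_0^t\ell(t',m)^{\eta'-b}\dd t'\lesssim\ell^{\,\eta'-b}\min\{\ell,T\}\le T^{\eta'-\eta}\ell^{\,1-b+\eta}.
\]
The initial value of $(W-\bar W)_{mm}$ is also $O(T^{\eta'-\eta}\ell^{\,1-b+\eta})$, because $\ell$ decreases in time and $1-b+\eta<0$. Hence \eqref{H1} holds with the factor $MT^{\eta'-\eta}\le1/4$. Together with Lemma~\ref{lem:consequences}(a), this gives $\mathcal N(t_2;z_0)\le1/4$, a contradiction.
\end{proof}

\subsection{Terminal trace and proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:vacuum}]
Take the solution of Proposition~\ref{prop:trapping}. By \eqref{eq:circle}, the circle $\rr(t)$ stays within $CT$ of $r_0$. On $I$ we have $\rho=W^{1/\alpha}\asymp\ell^k$, and
\[
|r-\rr(t)|\asymp\Bigl|\int_0^mV\Bigr|\asymp|m|\,\ell^{-k}.
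\]
The right side is $O(\tau^\beta)$ for $|m|\le\tau^b$, and it is comparable to $\ell^\beta$ otherwise. Hence
\[
\ell\asymp T-t+|r-\rr(t)|^{1/\beta}\qquad\text{on }I .
\]
Outside $I$ we have $|r-\rr(t)|\gtrsim\ell_1^\beta$, and Lemma~\ref{lem:outer} bounds $\rho$ above and below. This proves \eqref{eq:density-law}. In particular $\rho(t,\rr(t))\to0$ as $t\uparrow T$, so the lifespan is exactly $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheet}]
Outside $I$, the required bounds and limits follow from Lemma~\ref{lem:outer}. On $I$, the functions $q$ and $\Omega$ are bounded, and
\[
\divg\bu=\rho V^{(1)}=O(\ell^{-1}),\qquad r\Omega_r=\xi\rho EF=O(\ell^{-\beta}).
\]
At $m=0$ we have $F\asymp\tau^{1+k}$ by \eqref{H1}, so $r\Omega_r\asymp\tau^{-\beta}$ there. This gives the bounds for $\bu$ and $\nabla\bu$.

On $I$, the derivatives $\xi_t$, $q_t$ and $\rho_t=O(\ell^{k-1})$ are bounded, while $\Omega_t=O(\ell^{-1})$. So $r$, $u$, $\rho$ converge uniformly in $m$ as $t\uparrow T$, and $\Omega$ converges locally uniformly for $m\ne0$. The limit $r(T,\cdot)$ is continuous and strictly increasing, because $\xi_m\asymp\ell^{-k}$. The convergence therefore also holds in the variable $r$. By \eqref{eq:density-law}, the terminal density vanishes exactly at $r_*=r(T,0)$.

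Finally, $\Omega$ has weight $0$, so $|\Omega-\Psi(y)|\le M\ell^\eta$ on $I$. Letting $t\uparrow T$ at fixed $m\ne0$, we obtain
\[
|\Omega(T,m)-\omega_\pm|\le M|m|^{\eta/b}\qquad(0<\pm m\le m_1).
\]
This gives the one-sided limits and the jump.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
For $\alpha\le1$, global existence is \cite[Theorem~1.1]{HLM}. The viscosities there are twice ours, and this factor is removed by dilating $t$ and $x$ together. For $\alpha>1$, take the datum of Theorem~\ref{thm:vacuum}. By uniqueness, a global classical solution would agree with the constructed one on $[0,T)$. By \eqref{eq:density-law}, its density would then vanish at time $T$.
\end{proof}

\end{document}
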